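\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Procurement Auctions and the Limits of Concave Relaxations\\ for Submodular Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study procurement auctions in which the auctioneer has a public monotone submodular valuation, given by a value oracle, and wants to maximize value minus cost. If each seller owns one item, truthful mechanisms are known to match the optimal bi-criteria $(1-1/e,1)$-approximation. We show that truthfulness costs a polynomial factor once a seller may own many items. Even for a single seller with additive costs for $n$ items, every truthful-in-expectation mechanism with an $(n^{-1/22},1)$-approximation needs $2^{n^{\Omega(1)}}$ queries.

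The reason is a fact about submodular optimization itself: \emph{monotone submodular functions have no concave relaxation of subpolynomial gap that can be evaluated with polynomially many queries}. For relaxations in which the marginal value of an item never exceeds its stand-alone value, we determine the best possible gap. It is $n^{\theta\pm o(1)}$, where $\theta=1/(5+2\sqrt2)\approx0.1277$. The upper bound comes from a new polynomial-time relaxation. We use it to build an online auction for sellers with at most $k$ items each. The auction has non-negative auctioneer surplus and, up to any inverse-polynomial additive error, is truthful and gives a $(\widetilde\Omega(k^{-\theta}),1)$-approximation.
\end{abstract}

\section{Introduction}

In a procurement auction, an auctioneer buys items from sellers whose costs are private. If the auctioneer values a set $S$ at $f(S)$ and item $i$ costs $c_i$ to supply, the purchase creates welfare $f(S)-\sum_{i\in S}c_i$. For monotone submodular $f$, this objective is approximated in a bi-criteria sense. One can efficiently find a set of welfare at least $(1-1/e)f(\OPT)-\sum_{i\in\OPT}c_i$, and the constant is optimal~\cite{SVW,HFWK}.

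Deng, Karbasi, Mirrokni, Paes Leme, Velegkas and Zuo~\cite{Deng} showed that incentives come for free in this problem when every seller has one item. They transform the known greedy algorithms into mechanisms that
\begin{itemize}
\item make truthful participation optimal for every seller (IC and IR);
\item never pay more than the purchased set is worth (non-negative auctioneer surplus, NAS);
\item keep both the guarantee and the polynomial running time of the algorithm.
\end{itemize}
Their payments come from Myerson's lemma~\cite{Myerson}, which requires the type of a seller to be one number. A vendor with a catalogue, however, has a private cost for each product. We ask whether approximately optimal submodular optimization can still be made truthful for such sellers. The algorithmic problem does not depend on who owns the items, and the private information remains additive. The known impossibility results for submodular auctions~\cite{Dobzinski,DV} do not apply, because they rely on bidders who can misreport the submodular function.

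The main route to efficient multi-parameter mechanisms is to optimize a concave relaxation exactly~\cite{LS,DRY}. This leads to a question that involves no incentives.
\begin{quote}
\emph{Does every monotone submodular function have an efficiently computable concave relaxation that is within a constant factor of its multilinear extension?}
\end{quote}
Such a relaxation would do for maximization what the Lov\'asz extension does for minimization. The standard candidates each miss one requirement. The multilinear extension can be estimated but is not concave. The concave closure is within a factor $e/(e-1)$ of it but is hard to evaluate~\cite{CCPV}. Good relaxations are known for explicitly given subclasses, such as coverage functions and sums of budget-additive functions, and they underlie algorithms for offline, stochastic and online optimization~\cite{AS,KLHK,SiSalem}. The hardness of submodular maximization only excludes factors below $e/(e-1)$.

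\subsection{Our Results}

We answer both questions in the negative and quantify what can be achieved. Throughout,
\[
\theta=\frac1{5+2\sqrt2}\approx 0.1277 .
\]

Section~\ref{sec:relax} treats the optimization question. We prove that every concave relaxation that can be evaluated with polynomially many value queries has a polynomial gap. For \emph{regular} relaxations, in which marginal values are bounded by stand-alone values, we find the exact exponent. A gap of $\widetilde O(n^\theta)$ is attainable in polynomial time (Theorem~\ref{thm:upper}). A gap of $n^{\theta-\zeta}$ requires $2^{n^{\Omega(1)}}$ queries for every constant $\zeta>0$ (Theorem~\ref{thm:lower}).

Section~\ref{sec:framework} turns to mechanism design. We convert a relaxation of gap $K$ into an online mechanism for multi-item sellers that is IC, IR and NAS and gives a $(1/(2K),1)$-approximation (Theorem~\ref{thm:mech}). With our relaxation, $K=\widetilde O(k^\theta)$ for sellers with at most $k$ items, however many sellers there are.

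Section~\ref{sec:limits} shows that a polynomial loss is unavoidable. No truthful-in-expectation mechanism that makes polynomially many queries gives an $(n^{-1/22},1)$-approximation, even for one seller (Theorem~\ref{thm:impossible}). The same holds for every $(\alpha,\beta)$ with $\alpha\ge n^{-1/22}\max\{1,\beta\}$. The result places no restriction on the form of the mechanism and does not assume IR or NAS. Thus no transformation like that of~\cite{Deng} exists for multi-item sellers.

Appendix~\ref{apx:related} discusses earlier work and the ideas that we borrow from it.

\section{Preliminaries}\label{sec:prelim}

Let $\N$ be a set of $n$ items. A \emph{valuation} is a monotone submodular function $f:2^\N\to\R_{\ge0}$ with $f(\emptyset)=0$, accessed through value queries. We write $f(i)=f(\{i\})$ and $f(T\mid S)=f(S\cup T)-f(S)$. For a vector $x$, we write $x(S)=\sum_{i\in S}x_i$, and $x_S$ is $x$ with the coordinates outside $S$ set to zero. The indicator vector of $S$ is $\one_S$, and $\one=\one_\N$. The notation $\widetilde O,\widetilde\Omega$ hides polylogarithmic factors. All maps are assumed to be measurable.

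\paragraph{Relaxations.} For $x\in[0,1]^n$, the random set $R(x)$ contains each item $i$ independently with probability $x_i$. The multilinear extension of $f$ is $F(x)=\E f(R(x))$.

\begin{definition}
A \emph{relaxation scheme with gap $K$} assigns to each valuation $f$ on $\N$ a concave function $G_f:[0,1]^n\to\R$ such that
\[
F(x)\le G_f(x)\le K\cdot F(x)\qquad\text{for all }x .
\]
Its \emph{query complexity} is at most $Q$ if a randomized algorithm, given $x$, estimates $G_f(x)$ with expected absolute error at most $f(\N)/n$ using $Q$ value queries. The scheme is \emph{regular} if $G_f(x+t\one_{\{i\}})\le G_f(x)+tf(i)$ whenever $0\le t\le 1-x_i$.
\end{definition}

By Jensen's inequality, $F\le G_f$ just says that $G_f(\one_S)\ge f(S)$ for every $S$. Replacing $F$ in the upper bound by the concave closure would change the gap by at most a factor $e/(e-1)$~\cite{CCPV}. So the choice of independent rounding does not affect our exponents. The concave closure, the function $\min_S\{f(S)+\sum_ix_if(i\mid S)\}$, and the linear programming relaxation of coverage are all regular.

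\paragraph{Mechanisms.} The items are partitioned among the sellers. Seller $j$ owns $\N_j$, has private costs $c_i\ge0$ for $i\in\N_j$, and incurs cost $c(S\cap \N_j)$ when $S$ is bought. Utility is payment minus cost. A mechanism receives bids, queries $f$, and returns a random set $S$ and payments of finite expectation. It is
\begin{itemize}
\item \emph{IC} if truthful bidding maximizes each seller's expected utility, whatever the others bid;
\item \emph{IR} if truthful bidding gives non-negative expected utility;
\item \emph{NAS} if the payments always sum to at most $f(S)$.
\end{itemize}
Let $\OPT$ maximize $f(S)-c(S)$. Following~\cite{Deng}, a mechanism gives an \emph{$(\alpha,\beta)$-approximation} if under truthful bids
\[
\E[f(S)-c(S)]\ge\max\{0,\ \alpha f(\OPT)-\beta c(\OPT)\}.
\]
A property holds \emph{with slack $\eps$} if its defining inequality is violated by at most $\eps f(\N)$.

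\paragraph{Standard facts.} We use the following facts.
\begin{itemize}
\item[(F1)] We have $0\le\partial_iF\le f(i)$ and $\partial_i\partial_jF\le0$. In particular $F(tx)\ge tF(x)$ for $t\in[0,1]$~\cite{CCPV}.
\item[(F2)] Let $q_i(x)=\E f(i\mid R(x))\in[0,f(i)]$. Then $f(S)\le F(x)+q(x)\cdot\one_S$ for all $S$, by submodularity. Also $q(x)\cdot z\le F(z)$ for $0\le z\le x$, because $\partial_iF(tz)\ge\partial_iF(x)\ge q_i(x)$ for $t\in[0,1]$.
\item[(F3)] A non-decreasing concave function of a valuation is monotone and submodular. If $g$ is a valuation, then $S\mapsto\min_{T\subseteq S}\{|S\setminus T|+g(T)\}$ is a valuation whose marginals are at most $1$. The minimum of a submodular function equals the minimum of its Lov\'asz extension, which is convex~\cite{Lovasz}.
\item[(F4)] A convex $1$-Lipschitz function on $[0,1]^n$ can be minimized to additive error $\eps$, with probability $1-\eps$ and in time $\poly(n,1/\eps)$, given its values to accuracy $1/\poly(n,1/\eps)$~\cite{BLNR}.
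\end{itemize}

\section{Concave Relaxations for Submodular Optimization}\label{sec:relax}

\subsection{A Relaxation for Every Valuation}

\begin{theorem}\label{thm:upper}
There is a regular relaxation scheme with gap $\widetilde O(n^\theta)$. Each $G_f$ is continuous, and $G_f(x)$ can be computed to additive error $\eps f(\N)$, with probability $1-\eps$, in time $\poly(n,1/\eps)$.
\end{theorem}

The proof is in Appendix~\ref{apx:upper}. We start from the Poisson extension $\Phi(y)=F(1-e^{-y_1},\dots,1-e^{-y_n})$, which is not concave in general~\cite{DRY}. All entries of its Hessian are non-positive. Therefore its convexity in any direction is bounded by the rate at which its gradient falls along an increasing curve. We average $\Phi$ along a curve that depends on $x$, and we choose the curve so that its own concavity in $x$ pays for this loss. Roughly, the average is
\[
\int_0^{\sqrt{\ln m}} e^{-z^2}\,\Phi\big(y(x,z)\big)\,dz,\qquad
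y_i(x,z)=\frac1m\exp\Big(\tfrac12\big(\sqrt{\ln(mx_i)}+z\big)^2\Big).
\]
After scaling, it has gap $\widetilde O(m^{3-2\sqrt2})$ at points whose non-zero coordinates are at least about $1/m$. A linear function handles coordinates below $K^2/n$ with gap $K$, and submodular minimization combines the two. Solving $K=(n/K^2)^{3-2\sqrt2}$ gives $K=n^\theta$.

\subsection{A Matching Lower Bound}

\begin{theorem}\label{thm:lower}
For every $\zeta>0$ there is $\zeta'>0$ such that the following holds for large $n$. Every relaxation scheme with query complexity at most $2^{n^{\zeta'}}$ has gap at least $n^{1/16-\zeta}$. If the scheme is regular, its gap is at least $n^{\theta-\zeta}$.
\end{theorem}

The proof is in Appendix~\ref{apx:lower}. No single valuation can witness this bound, since each one has a relaxation of gap $e/(e-1)$. Moreover, the functions $G_f$ for different $f$ may be unrelated. The only link between them is that an evaluator cannot always tell two valuations apart.

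We construct a valuation $\tilde f$ and three points with $x^0=(x^{1}+x^{-1})/2$. An evaluator that is handed $x^v$ cannot distinguish $\tilde f$ from a simpler valuation $f^v$, and \emph{the simpler valuation is different for each of the three points}. Concavity of $G_{\tilde f}$ then transfers a lower bound from $(f^{\pm1},x^{\pm1})$ to $(f^0,x^0)$. The three simpler valuations have the same form, so the step can be repeated $\Theta(\log n)$ times. The value of the relaxation is preserved along the way, while the true value falls by a polynomial factor.

\section{A Mechanism Design Framework for Multi-Item Sellers}\label{sec:framework}

Algorithm~\ref{alg:mech} offers each arriving seller a menu of lotteries, priced by a relaxation of the residual valuation. Concavity is what allows the auctioneer to find the seller's favourite entry of the menu.

\begin{algorithm}[h]
\caption{An online mechanism for a relaxation scheme with gap $K$}\label{alg:mech}
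\KwData{Sellers arriving in any order, with bids $b$}
\KwResult{A set of purchased items and a payment to each seller}
$S_0=\emptyset$\;
\For{each arriving seller $j=1,2,\dots$}{
Let $f_j=f(\cdot\mid S_{j-1})$ on $\N_j$, with multilinear extension $F_j$ and relaxation $G_j$\;
Choose $x^j\in[0,1]^{\N_j}$ maximizing $G_j(x)/(2K)-b\cdot x$\;
Buy $R_j\sim R(x^j)$ and set $S_j=S_{j-1}\cup R_j$\;
Pay $f_j(R_j)\cdot G_j(x^j)/(2KF_j(x^j))$, where $0/0=0$\;
}
\end{algorithm}

\begin{theorem}\label{thm:mech}
Suppose that each seller owns at most $k$ items. For any continuous relaxation scheme with gap $K$ on at most $k$ items, Algorithm~\ref{alg:mech} is IC, IR and NAS and gives a $(1/(2K),1)$-approximation. With the scheme of Theorem~\ref{thm:upper} we have $K=\widetilde O(k^\theta)$. In that case the mechanism has a $\poly(n,1/\eps)$-time implementation that is NAS and has the other three properties with slack $\eps$.
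\end{theorem}

The proof is in Appendix~\ref{apx:mech}. The slack arises because expectations are estimated by sampling and the concave program is solved approximately.

\section{Limits of Truthful Procurement}\label{sec:limits}

A mechanism need not be designed around a relaxation. Nevertheless, none avoids a polynomial loss.

\begin{theorem}\label{thm:impossible}
There is $\zeta'>0$ such that the following holds for large $n$. Consider one seller with additive costs for $n$ items, and let $\beta\ge0$ and $\alpha\ge n^{-1/22}\max\{1,\beta\}$. No mechanism that makes at most $2^{n^{\zeta'}}$ value queries is IC and gives an $(\alpha,\beta)$-approximation for all valuations. This remains true if both properties are required only with slack $n^{-2}$.
\end{theorem}

The proof is in Appendix~\ref{apx:limits}. Under an IC mechanism, the seller's utility is convex in the costs. Its conjugate is a concave function of the purchase probabilities, and we can evaluate it by running the mechanism $O(n^2)$ times. The welfare guarantee forces this function to behave enough like a relaxation for the construction behind Theorem~\ref{thm:lower} to apply.

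\begin{remark}
The obstacle is the combination of incentives and efficiency. On the same instances, distorted greedy gives a $(1-1/e,1)$-approximation with polynomially many queries, and VCG is IC and optimal. Padding with worthless items extends the theorem to larger markets, with the number $k$ of items per seller in place of $n$. Hence the best loss achievable with $\poly(n)$ queries and slack $n^{-2}$ is $k^{\Theta(1)}$ whenever $k$ exceeds a sufficiently large power of $\log n$.
\end{remark}

\section{Conclusion}

Monotone submodular functions can be maximized to within a constant factor, but they cannot be efficiently relaxed to concave functions with a subpolynomial gap. As a result, incentives, which are free for single-item sellers, cost a polynomial factor for multi-item sellers. Our exponent is exact for regular relaxations. We have not determined it for arbitrary relaxations, where it lies in $[1/16,\theta]$, or for mechanisms, where it lies in $[1/22,\theta]$. Our lower bounds concern value queries, and it would be interesting to obtain them for succinctly described valuations under a standard complexity assumption.

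\appendix

\section{Related Work}\label{apx:related}

\paragraph{Procurement Auctions.} Our objective and the NAS requirement come from~\cite{Deng}. Later work on single-item sellers adds a budget to the welfare objective~\cite{Cui,Eden} and improves the guarantees for budget-feasible value maximization~\cite{Anag}. Neogi, Pashkovich and Swamy~\cite{NPS} study budget-feasible mechanisms for multi-item sellers. For submodular valuations, their mechanisms use demand oracles or stronger ones. The welfare analysis of Algorithm~\ref{alg:mech} adapts that of cost-scaled greedy~\cite{NET} and of its posted-price version in~\cite{Deng}.

\paragraph{Hardness of Truthful Mechanisms.} The closest earlier result is due to Dughmi and Vondr\'ak~\cite{DV}. Building on~\cite{Dobzinski,Vondrak}, they prove a polynomial lower bound for truthful-in-expectation mechanisms when the submodular function is \emph{private}. From them we take the plan of amplifying a symmetry gap over logarithmically many levels. Their argument uses the fact that the menu is fixed before the function is reported. Here the menu may depend on the function arbitrarily, which is why each step needs a valuation with three different appearances. Flattening a function near the directions that an algorithm can query is the smoothing device of the symmetry gap method~\cite{Vondrak}. Hiding a set of low value below a truncation appears in~\cite{GHIM,SF}. The convexity of truthful utilities is classical~\cite{Rochet}.

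\paragraph{Concave Relaxations.} Concave relaxations have been developed for coverage functions~\cite{AS,KLHK}, sums of matroid rank functions~\cite{CCPV,DRY}, deep submodular functions~\cite{BNB}, and sums of budget-additive functions~\cite{SiSalem}. Our definition is a version of the sandwich property of~\cite{SiSalem}. Iyer and Bilmes~\cite{IB} study tractable bounds on the concave closure of a general submodular function. Goemans et al.~\cite{GHIM} approximate a valuation on all sets within $O(\sqrt n\log n)$ by the square root of an additive function. That factor is nearly optimal when all queries are made in advance, whereas our evaluator queries after seeing $x$. The use of the Poisson extension for truthfulness comes from~\cite{DRY}, and its implementation with value queries is also only approximately truthful~\cite{DRVY}. Averaging an extension over scales is reminiscent of the non-oblivious potential of Filmus and Ward~\cite{FW}, which is not concave in general.

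\section{Omitted Details from Section~\ref{sec:relax}}

Write $\gamma=3-2\sqrt2=(\sqrt2-1)^2$. Since $1/\gamma=3+2\sqrt2$, we have $\gamma(1-2\theta)=\theta$.

\subsection{Construction of the Relaxation}\label{apx:upper}

\begin{lemma}\label{lem:H}
Let $m\ge e^4$. There is a threshold $x_{\min}=\widetilde O(1/m)$ such that every valuation has a continuous concave function $H:[0,1]^n\to\R_{\ge0}$ with the following properties.
\begin{itemize}
\item[(a)] $H(\one_S)\ge f(S)$ for all $S$.
\item[(b)] $H(x)\le\widetilde O(m^\gamma)F(x)$ whenever all non-zero coordinates of $x$ are at least $x_{\min}$.
\item[(c)] For fixed $x$, the function $T\mapsto H(x_T)$ is submodular.
\item[(d)] $H(x)$ is the mean of an efficiently samplable random variable in $[0,\widetilde O(m^\gamma)f(\N)]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Phi(y)=F(1-e^{-y_1},\dots,1-e^{-y_n})$ for $y\in\R_{\ge0}^n$. By (F1), its partial derivatives satisfy $\Phi_i\ge0$ and $\Phi_{ij}\le0$ for all $i,j$, including $i=j$. Hence $\Phi$ is concave along rays from the origin, and
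\begin{equation}\label{eq:Phi}
\Phi(tx)\le t\Phi(x)\le tF(x)\quad(t\ge1,\ x\in[0,1]^n),\qquad \Phi(t\one_S)\ge(1-e^{-t})f(S)\quad(t\ge0).
\end{equation}
Put $L=\sqrt{\ln m}\ge2$ and $s_+=\max\{s,0\}$. Define
\[
A(t)=\frac1m\int_{-\infty}^te^{s/L+s_+^2/2}\,ds,\qquad
B(u)=\frac{\int_{-\infty}^ue^{3s/L+s_+^2}\,ds}{\int_{-\infty}^Le^{3s/L+s_+^2}\,ds},\qquad
\rho(z)=e^{z/L-z_+^2}.
\]
The functions $A$ and $B$ are $C^2$ and increasing, and $B$ maps $(-\infty,L]$ onto $(0,1]$. They are chosen so that
\begin{equation}\label{eq:key}
\frac{\rho'(z)}{\rho(z)}+2\,\frac{A''(u+z)}{A'(u+z)}-\frac{B''(u)}{B'(u)}=2\big((u+z)_+-u_+-z_+\big)\le0 .
\end{equation}
If $x_i>0$, let $u_i=B^{-1}(x_i)$ and $y_i(x,z)=A(u_i+z)$. If $x_i=0$, let $y_i(x,z)=0$. Define
\[
H_0(x)=\int_{-\infty}^L\rho(z)\,\Phi\big(y(x,z)\big)\,dz .
\]
This function is continuous on the cube by dominated convergence.

\emph{Concavity.} Fix $x\in(0,1)^n$ and a direction $d\in\R^n$. Write $e_i=d_i/B'(u_i)$, $A_i'=A'(u_i+z)$, $A_i''=A''(u_i+z)$ and $g_i(z)=\Phi_i(y(x,z))\ge0$. The first two derivatives of $\Phi(y(x,z))$ in $x$ are locally bounded, uniformly in $z\le L$, and $\rho$ is integrable. So we may differentiate under the integral:
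\[
d^\top\nabla^2H_0(x)\,d=\int_{-\infty}^L\rho(z)\Big[\sum_{i,j}\Phi_{ij}A_i'A_j'e_ie_j+\sum_ie_i^2g_iA_i'\Big(\frac{A_i''}{A_i'}-\frac{B''(u_i)}{B'(u_i)}\Big)\Big]dz .
\]
Since $\Phi_{ij}\le0$, we have $\Phi_{ij}e_ie_j\le-\Phi_{ij}(e_i^2+e_j^2)/2$. Also $g_i'(z)=\sum_j\Phi_{ij}A_j'$. Therefore the double sum is at most $-\sum_ie_i^2A_i'g_i'(z)$. We integrate by parts. The boundary term vanishes at $-\infty$ and is non-positive at $L$, so
\[
-\int_{-\infty}^L\rho A_i'g_i'\,dz\le\int_{-\infty}^L\rho\, g_iA_i'\Big(\frac{\rho'}{\rho}+\frac{A_i''}{A_i'}\Big)dz .
\]
Now \eqref{eq:key} gives $d^\top\nabla^2H_0(x)\,d\le0$. By continuity, $H_0$ is concave on the closed cube.

\emph{Size.} In the rest of this proof, $\lesssim$, $\gtrsim$ and $\approx$ hide factors $L^{O(1)}$. We have
\[
A(t)\approx e^{t^2/2}/m\quad(0\le t\le2L),\qquad B(u)\approx e^{u^2}/m\quad(0\le u\le L).
\]
To bound each defining integral from above, replace $s_+$ by the upper limit. To bound it from below, keep only the last interval of length $1/L$.

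Let $x_{\min}=B(0)\approx1/m$. If $x_i\ge x_{\min}$, then $u_i\in[0,L]$, and for $z\le L$,
\[
y_i(x,z)\le A(u_i+z_+)\lesssim e^{(u_i+z_+)^2/2}/m\le e^{u_i^2+z_+^2}/m\lesssim e^{z_+^2}x_i .
\]
For $x$ as in (b), \eqref{eq:Phi} thus gives $H_0(x)\lesssim F(x)\int_{-\infty}^Le^{z/L}dz\lesssim F(x)$.

Next let $x=\one_S$, and let $z$ range over $[z_0,z_0+1/L]\subseteq[0,L]$, where $z_0=(\sqrt2-1)L$. For $i\in S$ we have $y_i(x,z)\ge A(\sqrt2L)\gtrsim1$. We also have $\rho(z)\gtrsim e^{-z_0^2}=m^{-\gamma}$. By \eqref{eq:Phi}, $H_0(\one_S)\gtrsim m^{-\gamma}f(S)$.

So a suitable multiple $H=m^\gamma L^{O(1)}H_0$ satisfies (a) and (b). For fixed $x$ and $z$, we have $\Phi(y(x_T,z))=\E f(R\cap T)$ for a random set $R$ that does not depend on $T$. This gives (c). For (d), sample $z$ with density proportional to $\rho$ and then sample $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
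First consider a valuation on at most $n$ items whose singleton values all lie in $[v,2v)$ for some $v>0$. Apply Lemma~\ref{lem:H} with $m=\max\{e^4,n^{1-2\theta}\}$, so that $m^\gamma=O(n^\theta)$. Let $b=n^{\theta-1}$, and let $q=q(b\one)$ be as in (F2). Define
\[
J(x)=\min_{T\subseteq\N}\big\{H(x_T)+q\cdot x_{\N\setminus T}\big\},\qquad
G(x)=\min\Big\{\sum_if(i)x_i,\ F(b\one)+J(x)\Big\}.
\]
As a minimum of finitely many continuous concave functions, $G$ is continuous and concave.

\emph{Lower bound on $G$.} For all $S$ and $T$, Lemma~\ref{lem:H}(a) and (F2) give
\[
H(\one_{S\cap T})+F(b\one)+q(S\setminus T)\ge f(S\cap T)+f(S\setminus T)\ge f(S).
\]
Also $\sum_{i\in S}f(i)\ge f(S)$. So $G(\one_S)\ge f(S)$, and hence $G\ge F$.

\emph{Upper bound on $G$.} We have $F(x)\ge v\Pr[R(x)\ne\emptyset]\ge\frac v2\min\{1,x(\N)\}$. If $x(\N)\le1$, the first term in the definition of $G$ is at most $4F(x)$. Otherwise $F(b\one)\le2vn^\theta\le4n^\theta F(x)$. To bound $J$, take $T=\{i:x_i\ge x_{\min}\}$. Then $H(x_T)\le\widetilde O(n^\theta)F(x)$ by Lemma~\ref{lem:H}(b). Let $\lambda=\max\{1,x_{\min}/b\}=\widetilde O(n^\theta)$. Since $x_{\N\setminus T}/\lambda\le b\one$, (F2) gives $q\cdot x_{\N\setminus T}\le\lambda F(x_{\N\setminus T}/\lambda)\le\lambda F(x)$. Thus $G\le\widetilde O(n^\theta)F$.

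\emph{Regularity.} It suffices to show that raising $x_i$ by $t$ raises $J$ by at most $tq_i\le tf(i)$. Let $T$ attain $J(x)$. If $x_i=0$ we may assume $i\notin T$. If $i\notin T$, the claim is immediate. Otherwise $h(s)=H(x_{T\setminus\{i\}}+s\one_{\{i\}})$ is concave, and $h(x_i)-h(0)\le q_ix_i$ by the optimality of $T$. Since $x_i>0$, it follows that $h(x_i+t)-h(x_i)\le q_it$.

\emph{Evaluation.} By Lemma~\ref{lem:H}(c) and (d), $J(x)$ is the minimum of a submodular function that is bounded by $\poly(n)f(\N)$ and can be estimated by sampling. Its Lov\'asz extension is $\poly(n)f(\N)$-Lipschitz and can be estimated too. So (F4) applies. The value $F(b\one)$ is also estimated by sampling.

\emph{General valuations.} Ignore the items with $f(i)=0$, and group the others into classes $C_\ell=\{i:2^\ell\le f(i)<2^{\ell+1}\}$. Let $G_f$ be the sum of the functions $G$ built for the restrictions of $f$ to the classes. It is continuous, concave and regular, and $G_f(\one_S)\ge\sum_\ell f(S\cap C_\ell)\ge f(S)$.

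For any $S$, let $\ell^*$ index the highest class that $S$ meets. The items of $S$ in classes below $\ell^*-\lceil\log_2n\rceil$ have total singleton value at most $2^{\ell^*}\le f(S)$. Hence $\sum_\ell f(S\cap C_\ell)\le(\lceil\log_2n\rceil+2)f(S)$. Taking $S=R(x)$ gives $\sum_\ell F(x_{C_\ell})\le O(\log n)F(x)$. So the gap is $\widetilde O(n^\theta)$.
\end{proof}

\subsection{The Hard Valuations}\label{apx:lower}

Fix constants $a\in(1/2,1)$, $\kappa\in\big(0,\frac{1-a}{2-a}\big)$ and $\eta\in(0,1/10)$. Then fix a sufficiently small constant $\delta\le1/6$. Asymptotic notation in $n$ may depend on all four constants. Let $2\le W\le n$, and let $\mathcal F_W$ be the class of valuations with $f(\N)\le W$ and $f(i)\le1$ for all $i$.

Put $r=(1+\delta)/(1-\delta)$. A \emph{grid} is a set $\Gamma=\{0\}\cup\{gr^j:j\in\mathbb Z\}$ with $g>0$. Define the increasing concave functions
\[
\Lambda(s)=W^{1-a}(W/n)^{\kappa a}s^a+n^\eta s^\eta,\qquad \tau(t)=4Wt^{1-\eta}+n^{3\eta}t^\eta .
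\]
Given \emph{labels} $p\in(0,1]^n$, let $w_p(T)=\sum_{i\in T}p_i^{-\kappa}$. Let $\lceil T\rceil$ be the least $t\in\Gamma$ such that $p_i\le t$ for all $i\in T$. Our valuations are
\begin{equation}\label{eq:f}
f_{p,\Gamma}(S)=\min\Big\{W,\ \min_{T\subseteq S}\big[\,|S\setminus T|+\Lambda(w_p(T))+\tau(\lceil T\rceil)\big]\Big\}.
\end{equation}
The function $\lceil T\rceil$ is the maximum over $T$ of fixed non-negative numbers, so it is a valuation. By (F3), $f_{p,\Gamma}\in\mathcal F_W$.

\subsubsection*{One valuation with three appearances}

For $v\in\{-1,0,1\}$, define a linear form on $\R_{\ge0}^2$ and a point by
\[
h_v(y_+,y_-)=(1+v\delta)^\kappa y_++(1-v\delta)^\kappa y_-,\qquad
\bar y^v=\tfrac12\big((1+v\delta)^{1-\kappa},(1-v\delta)^{1-\kappa}\big).
\]
The next lemma smooths the maximum of the three forms. It is where the bound on $\kappa$ is used.

\begin{lemma}\label{lem:gadget}
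For sufficiently small $\delta$, there is a function $\Psi:\R_{\ge0}^2\to\R_{\ge0}$, homogeneous of degree one, such that:
\begin{itemize}
\item[(a)] for each $v$, we have $\Psi\ge h_v$ everywhere and $\Psi=h_v$ in a neighbourhood of $\bar y^v$;
\item[(b)] $\Psi^a$ is continuous and non-decreasing, and away from the origin its partial derivatives are non-increasing in both arguments.
\end{itemize}
\end{lemma}

\begin{proof}
We take $\Psi=(y_++y_-)\nu(z)$, where $z=(y_+-y_-)/(y_++y_-)$. In this representation, $h_0$ corresponds to the constant $1$, and $h_{\pm1}$ corresponds to $b_0\pm b_1z$, where
\[
b_0=1-\tfrac12\kappa(1-\kappa)\delta^2+O(\delta^4),\qquad b_1=\kappa\delta+O(\delta^3).
\]
The lines $1$ and $b_0+b_1z$ meet at $z_0=(1-b_0)/b_1=(1-\kappa)\delta/2+O(\delta^3)$. The point $\bar y^v$ has $z=v(2z_0+O(\delta^3))$.

The bound on $\kappa$ says that $\kappa/(1-\kappa)<1-a$. So we can fix $\omega\in(0,1)$, independent of $\delta$, with $\kappa/((1-\kappa)\omega)<1-a$. Let $\nu$ be the even $C^1$ function with $\nu(0)=1$ whose second derivative is $b_1/(2\omega z_0)$ when $(1-\omega)z_0<|z|<(1+\omega)z_0$, and is zero elsewhere. Then $\nu=1$ near $0$, and $\nu=b_0+b_1|z|$ for $|z|\ge(1+\omega)z_0$. Since $\nu$ is convex and $1+\omega<2$, part (a) follows for small $\delta$.

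For signs $s,s'\in\{\pm1\}$, the partial derivatives are
\[
\Psi_s=\nu+(s-z)\nu'=1+O(\delta),\qquad \Psi\,\Psi_{ss'}=\nu\,\nu''\,(s-z)(s'-z).
\]
Since $\nu''$ vanishes unless $z=O(\delta)$, for small $\delta$ we get
\[
\Psi\,\Psi_{ss'}\le(1+O(\delta))\frac{\kappa}{(1-\kappa)\omega}\le(1-a)\Psi_s\Psi_{s'} .
\]
Thus $(\Psi^a)_{ss'}=a\Psi^{a-2}\big(\Psi\Psi_{ss'}-(1-a)\Psi_s\Psi_{s'}\big)\le0$ outside four rays. As $\Psi^a$ is $C^1$ away from the origin, this proves (b).
\end{proof}

For $p\in(0,1]$ and $s\in\{-1,0,1\}$, let
\[
\psi(p,s)=\begin{cases}(p+\delta)/(1+\delta)&\text{if $s=-1$ and $p>1-\delta$},\\ p/(1+s\delta)&\text{otherwise.}\end{cases}
\]
Draw $p\in(0,1]^n$ and $\sigma\in\{\pm1\}^n$ uniformly and independently. For $v\in\{-1,0,1\}$, let $p_i^v=\psi(p_i,v\sigma_i)$. Thus $p^0=p$. We record two properties.
\begin{itemize}
\item If $p_i\le1-\delta$ or $p_i^v\le1/(1+\delta)$, then $p_i=(1+v\sigma_i\delta)p_i^v$.
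\item Each $p^v$ is uniform on $(0,1]^n$. Given $p^v$, the signs are independent, and if $p_i^v\le1/(1+\delta)$, then $\sigma_i=\pm1$ with probability $\pi_\pm=(1\pm v\delta)/2$.
\end{itemize}
The second property is clear for $v=0$. For $v\ne0$, the branch $p/(1-\delta)$ contributes density $(1-\delta)/2$ on $(0,1]$. The branch $p/(1+\delta)$ contributes density $(1+\delta)/2$ on $(0,1/(1+\delta)]$, and the exceptional branch contributes the same density on the rest of $(0,1]$.

Fix a grid $\Gamma$. Let $\Gamma^0=\Gamma$ and $\Gamma^{\pm1}=\Gamma/(1+\delta)=\Gamma/(1-\delta)$. Write $T_\pm=\{i\in T:\sigma_i=\pm1\}$ and $\tilde w(T)=\Psi(w_p(T_+),w_p(T_-))$. Define
\[
\tilde f(S)=\min\Big\{W,\ \min_{T\subseteq S}\Big[\,|S\setminus T|+\Lambda(\tilde w(T))+\tau\Big(\frac{\lceil T_+\rceil+\lceil T_-\rceil}2\Big)\Big]\Big\}.
\]
By Lemma~\ref{lem:gadget}(b), $\tilde w^a$ is a valuation. Since $\eta<a$, the function $\Lambda(\tilde w)$ is an increasing concave function of $\tilde w^a$. So $\tilde f\in\mathcal F_W$ by (F3).

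\begin{lemma}\label{lem:hide}
Fix $v\in\{-1,0,1\}$, and condition on any value of $p^v$ with $\min_ip_i^v\ge n^{-2}$. For every fixed $S$,
\[
\Pr\big[\tilde f(S)\ne f_{p^v,\Gamma^v}(S)\big]\le e^{-\Omega(n^\eta)} .
\]
\end{lemma}

\begin{proof}
Define
\[
d(X)=\max_{T\subseteq X}\{|T|-\Lambda(w_{p^v}(T))\},\qquad \tilde d(X)=\max_{T\subseteq X}\{|T|-\Lambda(\tilde w(T))\}.
\]
By (F3), $d$ is supermodular and its marginals lie in $[0,1]$. Since $\tau$ is increasing,
\[
\tilde f(S)=\min\Big\{W,\ \min_{t_+,t_-\in\Gamma}\Big[\,|S|-\tilde d(\{i\in S:p_i\le t_{\sigma_i}\})+\tau\Big(\frac{t_++t_-}2\Big)\Big]\Big\}.
\]
Substitute $s_\pm=t_\pm/(1\pm v\delta)$. These thresholds range over $\Gamma^v$, and $(t_++t_-)/2=\pi_+s_++\pi_-s_-$. If one of $s_\pm$ exceeds $2/3$, this average exceeds $1/4$. The $\tau$-term is then at least $W$, so the pair can be omitted. For the remaining pairs, $t_\pm\le1-\delta$ and $s_\pm\le1/(1+\delta)$. Hence $p_i\le t_{\sigma_i}$ if and only if $p_i^v\le s_{\sigma_i}$.

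Let $X(s)=\{i\in S:p_i^v\le s\}$. With all thresholds ranging over $\Gamma^v\cap[0,2/3]$, we obtain
\begin{align*}
\tilde f(S)&=\min\{W,|S|-\max_{s_+,s_-}\tilde D(s_+,s_-)\},&
\tilde D(s_+,s_-)&=\tilde d(\{i\in S:p_i^v\le s_{\sigma_i}\})-\tau(\pi_+s_++\pi_-s_-),\\
f_{p^v,\Gamma^v}(S)&=\min\{W,|S|-\max_sD(s)\},&
D(s)&=d(X(s))-\tau(s).
\end{align*}
For $T\subseteq X(2/3)$, we have $w_{p^v}(T)=h_v(w_p(T_+),w_p(T_-))\le\tilde w(T)$. So $\tilde d\le d$ on all the sets above. We show that, with the stated probability, $\tilde D(s,s)=D(s)$ for all $s$, and no pair of unequal thresholds exceeds $\max_sD(s)$.

\emph{Equal thresholds.} Let $T$ attain $d(X(s))$, chosen as a function of $p^v$ and the set $X(s)$. If $T=\emptyset$, then $\tilde d(X(s))=d(X(s))=0$. Otherwise let $w=w_{p^v}(T)\ge1$ and $w_i=(p_i^v)^{-\kappa}$. Removing an item $i$ from $T$ does not improve the objective, so
\[
1\ge\Lambda(w)-\Lambda(w-w_i)\ge\Lambda'(w)w_i\ge\eta n^\eta w_i/w .
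\]
Hence $\sum_{i\in T}(w_i/w)^2\le1/(\eta n^\eta)$. The vector $(w_p(T_+),w_p(T_-))/w$ has conditional mean $\bar y^v$, and it is a sum of independent terms of size $O(w_i/w)$. By Hoeffding's inequality, it lies in the neighbourhood of Lemma~\ref{lem:gadget}(a) except with probability $e^{-\Omega(n^\eta)}$. In that case $\tilde w(T)=w$, and so $\tilde D(s,s)=D(s)$.

\emph{Unequal thresholds.} Let the thresholds be $s<s'$, and let $\pi\in\{\pi_+,\pi_-\}$ be the probability of the sign whose threshold is $s'$. The set in $\tilde D$ is $X(s)\cup Z$, where $Z$ contains each item of $X(s')\setminus X(s)$ independently with probability $\pi$. If $X(s')=X(s)$, then $\tilde D\le D(s)$. Otherwise $s'\ge n^{-2}$, and so $\tau(s')\ge n^\eta$.

The ratio $s/s'$ lies in the compact interval $[0,1/r]$, and $\tau$ is a positive combination of two strictly concave powers. So there is a constant $\chi\in(0,1/4)$, depending only on $\delta$ and $\eta$, such that
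\begin{equation}\label{eq:margin}
\begin{aligned}
\tau(\pi s'+(1-\pi)s)&\ge\pi\tau(s')+(1-\pi)\tau(s)+2\chi\tau(s')\\
&\ge(\pi+\chi)\tau(s')+(1-\pi-\chi)\tau(s)+\chi n^\eta .
\end{aligned}
\end{equation}
Add the items of $X(s')\setminus X(s)$ to $X(s)$ in increasing order of index, and let $y_i\in[0,1]$ be the resulting increments of $d$. Their sum is $Y=d(X(s'))-d(X(s))$. By supermodularity, $d(X(s)\cup Z)\le d(X(s))+y(Z)$. Since $\sum_iy_i^2\le Y$, Hoeffding's inequality gives $y(Z)\le(\pi+\chi)Y+\chi n^\eta$ except with probability $e^{-2\chi^2n^\eta}$. Together with \eqref{eq:margin}, this yields
\[
\tilde D(s_+,s_-)\le(\pi+\chi)D(s')+(1-\pi-\chi)D(s).
\]

Each bad event is indexed by one or two sets of the form $X(s)$ and at most one sign. There are at most $n+1$ such sets, so a union bound finishes the proof.
\end{proof}

\subsubsection*{Iterating the step}

Call a family $(G_f)_{f\in\mathcal F_W}$ of concave functions on $[0,1]^n$ \emph{accessible} if $|G_f|=O(n)$ and a randomized algorithm estimates $G_f(x)$ with expected absolute error $O(1)$ using at most $e^{n^{\eta/2}}$ queries. By clipping, we may assume that the estimate is also $O(n)$ in absolute value.

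For $\xi:(0,1]\to[0,1]$, write $\xi(p)=(\xi(p_1),\dots,\xi(p_n))$, and define
\[
V(\Gamma,\xi)=\E_p\,G_{f_{p,\Gamma}}(\xi(p)),\qquad (P\xi)(t)=\tfrac12\big(\xi(\psi(t,1))+\xi(\psi(t,-1))\big).
\]

\begin{lemma}\label{lem:step}
For an accessible family, $V(\Gamma,P\xi)\ge V(\Gamma/(1+\delta),\xi)-O(1)$, uniformly in $\Gamma$ and $\xi$.
\end{lemma}

\begin{proof}
Let $x^0=(P\xi)(p^0)$ and $x^{\pm1}=\xi(p^{\pm1})$. Then $x^0=(x^1+x^{-1})/2$, so
\begin{equation}\label{eq:mid}
G_{\tilde f}(x^0)\ge\tfrac12\big(G_{\tilde f}(x^1)+G_{\tilde f}(x^{-1})\big).
\end{equation}
Fix $v$, and condition on $p^v$ and on the coins of the estimator. This determines $x^v$. It also determines all queries that the estimator makes on input $x^v$ with the oracle $f_{p^v,\Gamma^v}$. If $\tilde f$ agrees with that oracle on these queries, the two runs have the same output.

The event $\min_ip_i^v<n^{-2}$ has probability at most $1/n$. By Lemma~\ref{lem:hide}, the outputs therefore differ with probability at most $1/n+e^{n^{\eta/2}}e^{-\Omega(n^\eta)}=O(1/n)$. The outputs are $O(n)$ and have expected error $O(1)$, so
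\[
\big|\E\,G_{\tilde f}(x^v)-\E\,G_{f_{p^v,\Gamma^v}}(x^v)\big|=O(1).
\]
Take expectations in \eqref{eq:mid} and use that each $p^v$ is uniform.
\end{proof}

The next proposition collects what we need for both lower bounds.

\begin{proposition}\label{prop:chain}
Fix $\eta\in(0,1/10)$, and let $(W,\mu)$ be one of
\[
\text{\rm(I)}\ (n^\theta,n^\theta),\qquad\text{\rm(II)}\ (n^{1/16},n^{1/16}),\qquad\text{\rm(III)}\ (n^{2/21},n^{1/21}).
\]
There are random valuations $f,g\in\mathcal F_W$, a random set $O$, and random vectors $x',x''\ge0$ with $x'+x''\le\one$, such that:
\begin{itemize}
\item[(a)] $|O|$ is binomial with parameters $n$ and $W/n$, and $f(O)=\min\{|O|,W\}$;
\item[(b)] $\E\,g(R(x'))=O(n^{3\eta})$;
\item[(c)] $\E\,x''(\N)$ is $o(W)$ in case {\rm(I)}, and is $O(1)$ in cases {\rm(II)} and {\rm(III)};
\item[(d)] every accessible family satisfies $\E\,G_g(x'+x'')\ge\E\,G_f(\frac\mu W\one_O)-O(\log n)$.
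\end{itemize}
\end{proposition}

\begin{proof}
We choose $a$, $\kappa$, $\delta$ and a constant $M\in(0,1)$ at the end. Let $\ell=\lceil2M\delta^{-2}\ln n\rceil$. Let $\xi_0$ equal $\mu/W$ on $(0,W/n]$ and $0$ elsewhere, and let $\xi_t=P^t\xi_0$. For uniform $p$ and any grid $\Gamma$, set
\[
f=f_{p,\Gamma/(1+\delta)^\ell},\qquad g=f_{p,\Gamma},\qquad O=\{i:p_i\le W/n\}.
\]
We will split $\xi_\ell(p)$ as $x'+x''$. Then $\ell$ applications of Lemma~\ref{lem:step} give (d). For $T\subseteq O$, we have $\Lambda(w_p(T))\ge W^{1-a}|T|^a\ge\min\{|T|,W\}$, which gives (a).

\emph{A random walk.} Let $Z_0$ be uniform on $(0,W/n]$. Draw $Z_{t+1}$ from the conditional law of $p_1$ given $\psi(p_1,\sigma_1)=Z_t$. The variable $\psi(p_1,\sigma_1)$ is uniform. So if $Z_t$ has density $\phi$, then for bounded $h$,
\[
\E h(Z_{t+1})=\E\big[h(p_1)\,\phi(\psi(p_1,\sigma_1))\big]=\int_0^1h\cdot P\phi .
\]
Thus $Z_t$ has density $n\xi_t/\mu$. As long as $Z_t\le1/(1+\delta)$, the next step multiplies it by $1\pm\delta$ with probability $(1\pm\delta)/2$. Let $Y_t$ be the walk that starts at $Y_0=nZ_0/W$ and always takes such steps. Couple the two walks so that $Y_t=nZ_t/W$ until $Z_t$ first exceeds $1/(1+\delta)$.

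Let $\mathcal E$ be any event on which $\max_{t\le\ell}Y_t\le n/W^2$. On $\mathcal E$ we have $Z_\ell=WY_\ell/n\le1/W$. Write $\xi_\ell=\xi'+\xi''$, where $n\xi'/\mu$ is the density of $Z_\ell$ restricted to $\mathcal E$. Put $x'=\xi'(p)$ and $x''=\xi''(p)$. Then
\begin{equation}\label{eq:tail}
\E\,x''(\N)=\mu\Pr[\text{not }\mathcal E].
\end{equation}
Almost surely, all labels in $R(x')$ are at most $1/W$. So $\tau(\lceil R(x')\rceil)\le\tau(r/W)=O(n^{3\eta})$. Moreover,
\[
\E\,w_p(R(x'))=\mu(n/W)^\kappa\,\E[Y_\ell^{-\kappa}\one_{\mathcal E}].
\]
This is $O(n)$, because $\mu\le W$ and $Y_t^{-\kappa}$ is a supermartingale with $\E Y_0^{-\kappa}=1/(1-\kappa)$. Taking $T=S$ in \eqref{eq:f} and applying Jensen's inequality to $\Lambda$, we get
\begin{equation}\label{eq:value}
\E\,g(R(x'))\le O(n^{3\eta})+W^{1-a}\mu^a\big(\E[Y_\ell^{-\kappa}\one_{\mathcal E}]\big)^a .
\end{equation}

\emph{Moments.} For $|\lambda|<1$, the $\lambda$-th moment of one step is
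\[
\tfrac12\big((1+\delta)^{1+\lambda}+(1-\delta)^{1+\lambda}\big)=\exp\big(\tfrac12\lambda(1+\lambda)\delta^2+O(\delta^4)\big).
\]
For $\lambda>0$, the process $Y_t^\lambda$ is a submartingale. So for fixed $\lambda\in(0,1)$, independence and Doob's maximal inequality give
\begin{equation}\label{eq:moments}
\E Y_\ell^{-\lambda}=O\big(n^{-M\lambda(1-\lambda)+O(\delta^2)}\big),\qquad
\Pr\Big[\max_{t\le\ell}Y_t>n^D\Big]=O\big(n^{M\lambda(1+\lambda)-D\lambda+O(\delta^2)}\big).
\end{equation}
Here $D$ is defined by $n^D=n/W^2$, and the constants in $O(\delta^2)$ are absolute.

\emph{Parameters.} We use the following table. In each case we take $\kappa$ sufficiently close to its supremum, and then $\delta$ sufficiently small.
\begin{center}
\begin{tabular}{cccccl}
\toprule
Case&$a$&$\frac{1-a}{2-a}$&$D$&$M$&Event $\mathcal E$\\
\midrule
(I)&$2-\sqrt2$&$1-1/\sqrt2$&$1-2\theta$&$D-\eta$&$\max_tY_t\le n^D$ and $Y_\ell\ge n^{M-\eta}$\\
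(II)&$2/3$&$1/4$&$7/8$&$1/2$&$\max_tY_t\le n^D$\\
(III)&$3/4$&$1/5$&$17/21$&$1/2$&$\max_tY_t\le n^D$\\
\bottomrule
\end{tabular}
\end{center}

In case (I), apply \eqref{eq:moments} with $\lambda=\eta$, using Markov's inequality for the lower tail. Each of the two conditions in $\mathcal E$ fails with probability $O(n^{-(1-M)\eta^2+O(\delta^2)})=o(1)$. So \eqref{eq:tail} gives (c). The supremum of $a\kappa$ is $\gamma$, so we may assume $a\kappa\ge\gamma-\eta$. Since $\gamma D=\theta$, the last term of \eqref{eq:value} is at most $n^{\theta-(\gamma-\eta)(D-2\eta)}\le n^{3\eta}$. This gives (b).

In case (II), take $\lambda=3/8$. Then $M\lambda(1+\lambda)-D\lambda=-9/128<-1/16$, which gives (c). By \eqref{eq:moments} with $\lambda=\kappa$, the last term of \eqref{eq:value} has exponent at most $\frac1{16}-\frac13\kappa(1-\kappa)+O(\delta^2)$. This tends to $0$ as $\kappa\to1/4$ and $\delta\to0$, which gives (b).

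In case (III), take $\lambda=3/10$. Then $M\lambda(1+\lambda)-D\lambda=-67/1400<-1/21$, which gives (c). The last term of \eqref{eq:value} has exponent at most $\frac5{84}-\frac38\kappa(1-\kappa)+O(\delta^2)$. This tends to $\frac5{84}-\frac3{50}<0$, which gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $0<\eta<\min\{\zeta/3,1/10\}$ and $\zeta'=\eta/2$. We may assume that the gap $K$ is at most $n^\theta$. In cases (I) and (II) we then have $0\le G_f\le KW\le n$ on $\mathcal F_W$, and the expected error of the estimator is at most $1$. So the scheme is accessible. In both cases $\mu=W$, and $\E\,G_f(\one_O)\ge\E\min\{|O|,W\}\ge W-\sqrt W$. By Proposition~\ref{prop:chain}(d),
\[
\E\,G_g(x'+x'')\ge(1-o(1))W .
\]
In case (II), (F1) bounds the left side by $K\big(\E\,g(R(x'))+\E\,x''(\N)\big)=O(Kn^{3\eta})$. Hence $K=\Omega(n^{1/16-3\eta})$.

If the scheme is regular, use case (I). The left side is then at most $\E\,G_g(x')+\E\,x''(\N)\le O(Kn^{3\eta})+o(W)$. Hence $K=\Omega(n^{\theta-3\eta})$.
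\end{proof}

\section{Omitted Details from Section~\ref{sec:framework}}\label{apx:mech}

\begin{proof}[Proof of Theorem~\ref{thm:mech}]
Condition on $S_{j-1}$, which does not depend on the bid of seller $j$. If the mechanism chooses $x$, the seller's expected utility is $G_j(x)/(2K)-c\cdot x$. A truthful bid maximizes this over all $x$, including $x=0$. So the mechanism is IC and IR. The payment is at most $f_j(R_j)/2$, and these bounds sum to $f(S)/2$, where $S$ is the final set. So the mechanism is NAS.

Fix any set $O$, and let $O_j=O\cap\N_j$. Under truthful bids, the expected welfare added by seller $j$, given $S_{j-1}$, is
\[
F_j(x^j)-c\cdot x^j\ge\frac{F_j(x^j)}2+\frac{G_j(x^j)}{2K}-c\cdot x^j\ge\frac{F_j(x^j)}2+\frac{f(O_j\mid S_{j-1})}{2K}-c(O_j).
\]
By submodularity and monotonicity, $\sum_jf(O_j\mid S_{j-1})\ge\sum_jf(O_j\mid S)\ge f(O)-f(S)$. Also $\sum_j\E F_j(x^j)=\E f(S)$. Summing over $j$ and using $K\ge1$, we get
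\[
\E[f(S)-c(S)]\ge\frac{\E f(S)}2+\frac{f(O)-\E f(S)}{2K}-c(O)\ge\frac{f(O)}{2K}-c(O).
\]
Taking $O=\OPT$ and $O=\emptyset$ gives the approximation guarantee.

For the implementation, let $\eps'=\eps/\poly(n)$. By regularity, setting $x_i=0$ whenever $b_i>f(i)$ does not lower the maximum in line 4. On the remaining coordinates, the objective is concave and $\poly(n)f(\N)$-Lipschitz, because our relaxation is non-decreasing and regular. By Theorem~\ref{thm:upper} and (F4), we can find a point $x$ within $\eps'f(\N)$ of the maximum with probability $1-\eps'$.

Next compute non-negative estimates $\hat G$ and $\hat F$ such that, with probability $1-\eps'$,
\[
G_j(x)-\eps'f(\N)\le\hat G\le G_j(x),\qquad F_j(x)\le\hat F\le F_j(x)+\eps'f(\N).
\]
Draw $R_j\sim R(x)$ independently of the estimates, and pay $\min\{1/2,\hat G/(2K\hat F)\}\cdot f_j(R_j)$. NAS still holds always.

For every bid, the expected payment given $x$ is within $O(\eps')f(\N)$ of $G_j(x)/(2K)$. So no bid earns more than the best entry of the menu plus $O(\eps')f(\N)$. A truthful seller never incurs cost above $nf(\N)$, and so loses at most $O(n\eps')f(\N)$ in expectation relative to that entry. The same error enters the welfare inequality once per seller. All errors together are at most $\eps f(\N)$.
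\end{proof}

\section{Omitted Details from Section~\ref{sec:limits}}\label{apx:limits}

\begin{lemma}\label{lem:conjugate}
Let $0<\alpha\le1$. Suppose that a mechanism for one seller makes at most $Q$ queries, is IC, and gives an $(\alpha,1)$-approximation, both with slack $n^{-2}$. Then there are concave functions $(G_f)_{f\in\mathcal F_W}$ on $[0,1]^n$ such that:
\begin{itemize}
\item[(a)] $-O(1)\le G_f\le O(n)$;
\item[(b)] $G_f(x)\le O(\log n)F(x)+O(1)$;
\item[(c)] if $f(O)\ge|O|/2$ and $0\le t\le\alpha$, then $G_f(t\one_O)\ge t\alpha f(O)/32-O(1)$;
\item[(d)] $G_f(x)$ can be estimated with expected absolute error $O(1)$ using $2n^2Q$ queries.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $f\in\mathcal F_W$. Since $f(\N)\le n$, each inequality is violated by at most $1/n$. Let $S(c)$ be the random set bought on bid $c$, and let $y(c)=\E\one_{S(c)}$. Let $U(c)$ be the expected truthful utility at $c$ minus the expected truthful utility at $\bar c=2\cdot\one$. IC and the non-negativity of welfare give, for all $c,c'\ge0$,
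\begin{align}
U(c)&\ge U(c')+(c'-c)\cdot y(c')-1/n,\label{eq:IC}\\
c\cdot y(c)&\le\E f(S(c))+1/n.\label{eq:nonneg}
\end{align}
Define
\[
G_f(x)=\inf_{c\in[0,3]^n}\{U(c)+c\cdot x\}.
\]
It is concave, as an infimum of affine functions of $x$.

(a) Since $f(S)\le|S|$, \eqref{eq:nonneg} gives $\one\cdot y(\bar c)\le1/n$. Applying \eqref{eq:IC} in both directions between $c$ and $\bar c$, we get
\begin{equation}\label{eq:Ubounds}
U(c)\ge-3/n\quad\text{for }c\in[0,4]^n,\qquad U(c)\le(\bar c-c)\cdot y(c)+1/n\quad\text{for all }c\ge0.
\end{equation}
Hence $-3/n\le G_f\le U(0)\le2n+1$.

(b) Let $q=q(x)\in[0,1]^n$ be as in (F2), and let $c=2q+\one/n\in[0,3]^n$. For any $c'\ge c$, \eqref{eq:nonneg} and (F2) give
\[
c'\cdot y(c')\le F(x)+q\cdot y(c')+1/n\le F(x)+\tfrac12c'\cdot y(c')+1/n .
\]
So $c'\cdot y(c')\le2F(x)+2/n$. By \eqref{eq:IC} for true cost $2c'$ and bid $c'$, we get $U(c')\le U(2c')+2F(x)+3/n$. After $\lceil\log_22n\rceil$ doublings starting from $c$, the cost vector dominates $\bar c$. There $U\le1/n$ by \eqref{eq:Ubounds}. Thus $U(c)\le O(\log n)F(x)+O(1)$. Finally, $c\cdot x\le2F(x)+1$ by (F2).

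(c) Let $c\in[0,3]^n$. If $c(O)\ge\alpha f(O)/8$, then $U(c)+tc(O)\ge t\alpha f(O)/8-3/n$. Otherwise define $c_i'=c_i+\alpha/16$ for $i\in O$ and $c_i'=3$ for $i\notin O$. Then $c\le c'\le4\cdot\one$ and $c'(O)\le\alpha f(O)/4$.

At cost $c'$, every optimal set $\OPT$ is contained in $O$. It satisfies $f(\OPT)\ge f(O)-c'(O)\ge3f(O)/4$ and $c'(\OPT)\le\alpha f(O)/4$. So the expected welfare of the mechanism is at least $\alpha f(O)/2-1/n$. At this cost, the welfare of any set $S$ is at most $|S\cap O|$. Therefore $y(c')\cdot\one_O\ge\alpha f(O)/2-1/n$. By \eqref{eq:IC} and \eqref{eq:Ubounds},
\[
U(c)\ge U(c')+\frac\alpha{16}\,y(c')\cdot\one_O-\frac1n\ge\frac{\alpha^2f(O)}{32}-O(1).
\]
Since $t\le\alpha$, this proves (c).

(d) Let $h(c)=U(c)+c\cdot x$. By \eqref{eq:IC},
\[
h(c')-h(c)\le(x-y(c'))\cdot(c'-c)+1/n .
\]
One run of the mechanism on $c'$ gives the vector $x-\one_{S(c')}$, which has mean $x-y(c')$ and norm at most $\sqrt n$. Run $n^2$ steps of projected online gradient descent on $[0,3]^n$, with these vectors as linear losses. The regret of this method is at most a constant times the product of the diameter, the largest norm, and the square root of the number of steps~\cite{Zinkevich}. Here that is $O(\sqrt n\cdot\sqrt n\cdot n)=O(n^2)$. So a uniformly random iterate $c$ satisfies $\E\,h(c)\le G_f(x)+O(1)$, and always $h(c)\ge G_f(x)$.

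It remains to estimate $U(c)$. Let $\Delta=(\bar c-c)/n$, so that $\|\Delta\|_1\le2$, and let $c^j=c+j\Delta$. By \eqref{eq:IC},
\[
\Delta\cdot y(c^{j+1})-1/n\le U(c^j)-U(c^{j+1})\le\Delta\cdot y(c^j)+1/n .
\]
Summing over $j=0,\dots,n-1$ shows that $U(c)$ is within $3$ of $\sum_{j<n}\Delta\cdot y(c^j)$. Estimate each term by the average of $n$ independent runs. The total variance is at most $4$. Altogether we have run the mechanism $2n^2$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:impossible}]
Let $\alpha_0=n^{-1/22}$ and $\lambda=\alpha_0/\alpha$. By assumption, $\lambda\le1$ and $\lambda\beta\le1$. Hence
\[
\max\{0,\alpha f(\OPT)-\beta c(\OPT)\}\ge\lambda\big(\alpha f(\OPT)-\beta c(\OPT)\big)\ge\alpha_0f(\OPT)-c(\OPT).
\]
So it suffices to rule out an $(\alpha_0,1)$-approximation.

Let $\eta=1/2000$ and $\zeta'=\eta/3$, and suppose that such a mechanism exists. Use case (III) of Proposition~\ref{prop:chain}. By parts (a) and (d) of Lemma~\ref{lem:conjugate}, the family constructed there is accessible for large $n$.

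With probability $1-o(1)$ we have $W/2\le|O|\le2W$, and then $f(O)\ge\max\{|O|,W\}/2$. Also $\mu/W=n^{-1/21}\le\alpha_0$. Parts (a) and (c) of Lemma~\ref{lem:conjugate} give
\[
\E\,G_f\Big(\frac\mu W\one_O\Big)=\Omega(\alpha_0\mu)=\Omega(n^{1/462}).
\]
On the other hand, Lemma~\ref{lem:conjugate}(b), (F1), and parts (b) and (c) of Proposition~\ref{prop:chain} give
\[
\E\,G_g(x'+x'')\le O(\log n)\big(\E\,g(R(x'))+\E\,x''(\N)\big)+O(1)=O(n^{3\eta}\log n).
\]
Since $3\eta<1/462$, these two bounds contradict Proposition~\ref{prop:chain}(d) for large $n$.
\end{proof}

\end{document}
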